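\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\env}{env}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Heterogeneous pressure laws below the Lions exponent]{Compressible Navier--Stokes equations with heterogeneous pressure laws below the Lions exponent}
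\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct global weak solutions of the compressible Navier--Stokes equations for pressure laws $P(t,x,\rho)$ that need not be monotone in the density. In dimension three the growth exponent may be any $\gamma\ge5/3$, where $\gamma>9/5$ was required before. Compactness of the density uses only a one-sided local Lipschitz bound on $P$, with no growth condition and no regularity in $(t,x)$. For laws that increase at large densities, $\gamma>9/8$ is enough. The main step shows that Serre's inviscid estimate $\rho\in L^{\gamma+1/d}_{t,x}$ holds without loss in the presence of viscosity, for every $\gamma>1$. It rests on a system of Monge--Amp\`ere obstacle problems.
\end{abstract}

\maketitle

\section{Introduction and main result}

Global weak solutions of the barotropic compressible Navier--Stokes system with constant viscosities were first constructed by P.-L.~Lions \cite{Li}, for $P=a\rho^\gamma$ with $\gamma\ge9/5$ in dimension $d=3$. E.~Feireisl, A.~Novotn\'y and H.~Petzeltov\'a \cite{FNP} reached $\gamma>3/2$, and E.~Feireisl \cite{Fe02} allowed the pressure to decrease on a bounded range of densities. For the power law, two recent preprints go further. G.~Hong, H.~Peng and C.~Zhu \cite{HPZ} obtain $\gamma>4/3$ on $\T^3$, and Y.~Liu and P.~Zhang \cite{LZ} obtain $\gamma>9/8$ on $\R^3$. Both use the monotonicity of the pressure.

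Laws that may decrease at arbitrarily large densities were first treated by D.~Bresch and P.-E.~Jabin \cite{BJ}, under the conditions $|P'(s)|\le Cs^{\tilde\gamma-1}$ and $\gamma>(\max(2,\tilde\gamma)+1)\,d/(d+2)$. D.~Bresch, P.-E.~Jabin and F.~Wang \cite{BJW} extended this to laws $P(t,x,\rho)$, with $\tilde\gamma=\gamma>3d/(d+2)$, as a step towards heat-conducting fluids \cite{BJW2}. The threshold $3d/(d+2)$ is the value at which Lions's space-time exponent $\gamma+2\gamma/d-1$ for the density equals $2$. It excludes the monatomic exponent $5/3$ in dimension three. We lower this threshold and remove the growth condition on $\partial_sP$.

Fix $d\ge2$ and an arbitrary $T>0$, and let $\T^d=\R^d/\Z^d$ and $Q=(0,T)\times\T^d$. The system is
\begin{equation}\label{NS}
\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\partial_t(\rho u)+\dv(\rho u\otimes u)-\mu\Delta u-(\mu+\lambda)\nabla\dv u+\nabla\big(P(t,x,\rho)\big)=0,\\
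&\rho|_{t=0}=\rho_0,\qquad \rho u|_{t=0}=\rho_0u_0,
\end{aligned}
\end{equation}
where $\mu>0$ and $\lambda+2\mu/d>0$. We write $\mu_*=2\mu+\lambda$. The function $P(t,x,s)$ is measurable in $(t,x)$ and continuous in $s\ge0$. The hypotheses come in two groups.

\medskip\noindent -- Assumptions used for the \emph{energy}. There are $\gamma>1$, $q\in[\gamma,\gamma+1/d)$ and a function $P_0\ge0$ such that $P_0$, $\partial_tP_0$, $\nabla_xP_0$ are continuous on $\overline Q\times[0,\infty)$ and
\begin{align}
&|P-P_0|\le R(t,x)+Cs^{q/2}\quad\text{with } R\in L^2(Q),\tag{H1}\label{H1}\\
&P_0\ge C^{-1}s^\gamma-C,\qquad P_0=0\ \text{ for } s\le1,\tag{H2}\label{H2}\\
&|\partial_tP_0|\le Cs^q+\theta(t)\quad\text{with }\theta\in L^1(0,T),\qquad |\nabla_xP_0|\le Cs^{(q+1)/2}.\tag{H3}\label{H3}
\end{align}
The sign of $P_0$ and its vanishing for $s\le 1$ are normalizations, obtained by multiplying $P_0$ by a cutoff in $s$.

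\medskip\noindent -- Assumptions used for the \emph{compactness} of the density. Only one of the two is needed. The first is that for every $k\ge1$ there is $0\le L_k\in L^1(Q)$ with
\begin{equation}
P(t,x,s)-P(t,x,s')\ge-L_k(t,x)\,(s-s')\qquad\text{for } 1/k\le s'\le s\le k.\tag{H4}\label{H4}
\end{equation}
The second is that there are $c_0>0$ and $0\le\Lambda\in L^2(Q)$ with
\begin{equation}
P(t,x,s)-P(t,x,s')\ge\Big(c_0-\frac{\Lambda(t,x)}{s}\Big)(s-s')\qquad\text{for } 0\le s'<s.\tag{H5}\label{H5}
\end{equation}

\noindent\emph{The energy.} We set
\[
W(t,x,s)=s\int_0^s\frac{P_0(t,x,\xi)}{\xi^2}\,d\xi,\qquad
\mathcal D(u)=\int_{\T^d}\big(\mu|\nabla u|^2+(\mu+\lambda)(\dv u)^2\big)\,dx .
\]
Below, $\partial_tW$ and $\nabla_xW$ are derivatives at fixed $s$. Finally, let
\[
\gamma_d=\max\Big\{1,\ \frac d2-\frac{d}{4(d-1)}\Big\}.
\]

\begin{theorem}\label{main}
Let $P$ satisfy \eqref{H1}--\eqref{H3} with $\gamma>\gamma_d$. Assume one of the following:
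\begin{itemize}
\item[(i)] $\gamma\ge2-1/d$ and \eqref{H4} holds;
\item[(ii)] \eqref{H5} holds.
\end{itemize}
Let $\rho_0\ge0$ have positive mass, and let $E_0=\int_{\T^d}(\frac12\rho_0|u_0|^2+W(0,x,\rho_0))\,dx$ be finite. Then \eqref{NS} has a renormalized weak solution on $Q$ with
\begin{gather*}
u\in L^2(0,T;H^1),\qquad \rho|u|^2\in L^\infty(0,T;L^1),\qquad P(t,x,\rho)\in L^1(Q),\\
\rho\in C([0,T];L^\gamma\ \mathrm{weak})\cap L^{\gamma+1/d}(Q).
\end{gather*}
For a.e.\ $t$ it satisfies, with all functions of $s$ evaluated at $s=\rho$,
\begin{equation}\label{energy}
\int_{\T^d}\Big(\frac12\rho|u|^2+W\Big)(t)+\int_0^t\mathcal D(u)
\le E_0+\int_0^t\!\!\int_{\T^d}\big((P-P_0)\dv u+\partial_tW+u\cdot\nabla_xW\big).
\end{equation}
\end{theorem}

\begin{remark}
The admissible exponents are as follows.
\[
\begin{array}{c|cccc}
 & d=2 & d=3 & d=4 & d\ge5\\ \hline
\text{(i)} & \gamma\ge3/2 & \gamma\ge5/3 & \gamma\ge7/4 & \gamma>\gamma_d\\
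\text{(ii)} & \gamma>1 & \gamma>9/8 & \gamma>5/3 & \gamma>\gamma_d
\end{array}
\]
Case (i) is new for homogeneous laws as well. It covers every continuous $P(s)\ge C^{-1}s^\gamma-C$ that is locally Lipschitz on $(0,\infty)$, such as $s^{5/3}(2+\sin e^s)$ when $d=3$. Case (ii) covers $s^\gamma+\vartheta(t,x)h(s)$ with $\vartheta\in L^2(Q)$ and $h$ Lipschitz with compact support.
\end{remark}

\begin{remark}\label{limits}
The hypotheses of \cite{BJW} imply \eqref{H1}--\eqref{H4}, with one proviso (see Appendix~\ref{compare}). There $\partial_tP_0$ may grow with any exponent below $\gamma+2\gamma/d-1$, which is more than \eqref{H3} allows if $\gamma>(d+1)/2$. The energy estimate in \cite[Appendix A.1, Step 3]{BJW} bounds this term by $\int\rho^\gamma$, and that growth is covered by \eqref{H3}.

For the power law in dimension three we do not improve the exponent $9/8$ of \cite{LZ}. Case (ii) extends it to heterogeneous, non-monotone laws. We do not know whether \eqref{H4} suffices when $\gamma<2-1/d$.
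\end{remark}

\section{The approximate system, an outline of the proof and a priori estimates}

\subsection{The approximate system with truncated and artificial pressures}\label{approx}

Fix an integer $\Gamma>\max(\gamma,d,3)$. By \eqref{H1}, $P\in L^2(Q;C([0,n]))$ for each $n\ge1$. By density there is a Lipschitz function $\tilde P_n$ on $\overline Q\times[0,n]$, vanishing at $t=0$, such that
\[
r_n:=\sup_{s\le n}|\tilde P_n-P|\quad\text{satisfies}\quad\|r_n\|_{L^2(Q)}\le1/n .
\]
We write $s\wedge n=\min(s,n)$ and $\delta_n=n^{\gamma-\Gamma}$. We solve \eqref{NS} with the pressure and data
\begin{equation}\label{Pn}
\delta_ns^\Gamma+\tilde P_n(t,x,s\wedge n),\qquad \rho_{0,n}=\rho_0\wedge n,\qquad u_{0,n}=u_0 .
\end{equation}
This pressure is a large power plus a bounded Lipschitz function. The following statement is therefore the special case $P_0=\delta_ns^\Gamma$ of \cite[Theorem 1.1]{BJW}.

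\begin{theorem}[\cite{BJW}]\label{thapp}
Problem \eqref{NS}, \eqref{Pn} has a weak solution with $\rho_n\in L^\infty(0,T;L^\Gamma)$ and $u_n\in L^2(0,T;H^1)$ such that, for a.e.\ $t$,
\[
\Big[\int_{\T^d}\Big(\frac12\rho_n|u_n|^2+\frac{\delta_n\rho_n^\Gamma}{\Gamma-1}\Big)\Big]_0^t+\int_0^t\mathcal D(u_n)\le\int_0^t\!\!\int_{\T^d}\tilde P_n(\cdot,\rho_n\wedge n)\dv u_n .
\]
\end{theorem}

The uniform estimates concern the generic system
\begin{equation}\label{gen}
\partial_t\rho+\dv(\rho u)=0,\qquad\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla\Pi=\dv S
\end{equation}
on $Q_\tau=(0,\tau)\times\T^d$ with $\tau\le T$, where $S$ is a matrix field. For some $c,\bar M>0$ and $Y\ge1+T$ we assume
\begin{equation}\label{genb}
\rho\ge0,\quad\Pi\ge c\rho^\gamma,\quad\int_{\T^d}\rho\le\bar M,\quad
\esssup_{t<\tau}\int_{\T^d}\rho|u|^2+\int_{Q_\tau}(\Pi+|S|^2)\le Y .
\end{equation}
The next result is the main new estimate.

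\begin{theorem}\label{thgain}
Let $\gamma>1$. Every distributional solution of \eqref{gen} with \eqref{genb} satisfies
\[
\int_{Q_\tau}\rho^{1/d}\,\Pi\le CY,\qquad C=C(d,\gamma,c,\bar M).
\]
\end{theorem}

For $S=0$, the control of $\rho^{1/d}\Pi$ is D.~Serre's compensated integrability \cite{Se}. For viscous flows in dimension three, \cite{HPZ} obtains $\rho\in L^p$ for $p<\gamma+1/6$. That bound does not give $\rho\in L^2$ for any $\gamma<9/5$, whereas Theorem~\ref{thgain} gives it for $\gamma\ge5/3$.

When $\gamma$ is small, the convective term also requires a bound on the momentum.

\begin{theorem}\label{thmom}
Let $\gamma>\gamma_d$ and $\tau=T$. There is $\sigma=\sigma(d,\gamma)\in(0,1/2)$ such that \eqref{gen} and \eqref{genb} imply
\[
\|\rho u\|_{L^2(0,T;H^{-1+2\sigma})}\le C(d,\gamma,c,\bar M,T,Y).
\]
\end{theorem}

For the power law on $\R^3$, such a bound is due to Liu and Zhang \cite{LZ}. So are the ideas of deriving it from a projected determinant estimate and of using it in the effective flux identity. Appendix~\ref{appmom} contains a short proof in the form needed here. The last ingredient is compactness.

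\begin{theorem}\label{thcomp}
Under the assumptions of Theorem~\ref{main}, a subsequence of $\rho_n$ converges strongly in $L^p(Q)$ for all $p<\gamma+1/d$.
\end{theorem}

\noindent\emph{Idea of the proof of Theorem~\ref{thgain}.} Serre tests \eqref{gen} with the gradient of a convex function of $(t,x)$ that solves a Monge--Amp\`ere equation. The Hessian of this function need not be bounded in $L^2$, so it cannot be paired with $S$. Capping the Hessian at a height $K$, as in \cite{HPZ}, costs $K^{1/2}$ and loses half of the gain.

We use a sequence of caps $K_j$. On the set $S_j$ where the $j$-th cap has to be raised, we let the second time derivative go down to about $-h_j$. This makes $|S_j|$ as small as about $(h_jK_j)^{-1}$, so the spatial Hessian is in $L^2$ if $h_j\gg K_j$. The loss of convexity costs $h_j\int_{S_j}\rho$, and the pressure absorbs this if $h_j\ll K_j^\gamma$. The two requirements are compatible because $\gamma>1$.

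\subsection{Energy estimates}

Let $p_n$ be the pressure \eqref{Pn} evaluated at $s=\rho_n$. We split it as $p_n=\Pi_n-C_1+\pi_n$, where
\[
\Pi_n=P_0(\cdot,\rho_n\wedge n)+\delta_n\rho_n^\Gamma+C_1,\qquad\pi_n=(\tilde P_n-P_0)(\cdot,\rho_n\wedge n).
\]
Since $\delta_ns^\Gamma\ge s^\gamma$ for $s\ge n$, we can fix $c$ and $C_1$, independent of $n$, so that $\Pi_n\ge c\rho_n^\gamma$. Let $W_n$ be defined like $W$, with $P_0(t,x,s\wedge n)$ in place of $P_0$. By \eqref{H1}--\eqref{H3},
\begin{equation}\label{ptw}
|\pi_n|\le R+r_n+C\rho_n^{q/2},\qquad|\partial_tW_n|\le\theta(t)s+Cs^q,\qquad|\nabla_xW_n|\le Cs^{(q+1)/2}.
\end{equation}
Put
\[
E_n(t)=\int_{\T^d}\Big(\frac12\rho_n|u_n|^2+W_n(\cdot,\rho_n)+\frac{\delta_n\rho_n^\Gamma}{\Gamma-1}\Big).
\]
The function $W_n$ is $C^1$, is affine in $s$ for $s\ge n$, and satisfies $s\partial_sW_n-W_n=P_0(\cdot,s\wedge n)$. Lemma~\ref{DL} and Theorem~\ref{thapp} therefore give
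\begin{equation}\label{en}
E_n(t)+\int_0^t\mathcal D(u_n)\le E_n(0)+\int_{Q_t}\big(\pi_n\dv u_n+\partial_tW_n+u_n\cdot\nabla_xW_n\big).
\end{equation}
Moreover $E_n(0)\to E_0$ by dominated convergence, since $\delta_n\rho_{0,n}^\Gamma\le\rho_0^\gamma$ and $W\ge C^{-1}s^\gamma-C$.

\begin{lemma}\label{bounds}
The following quantities are bounded uniformly in $n$:
\[
\esssup_t\int_{\T^d}(\rho_n|u_n|^2+\rho_n^\gamma),\quad\|u_n\|_{L^2H^1},\quad\int_Q\rho_n^{1/d}\Pi_n,\quad\|\pi_n\|_{L^2(Q)},\quad\|\rho_nu_n\|_{L^2H^{-1+2\sigma}}.
\]
\end{lemma}

\begin{proof}
Set
\[
Y(\tau)=1+T+\esssup_{t<\tau}E_n+\int_{Q_\tau}|\nabla u_n|^2,\qquad Z(\tau)=\int_{Q_\tau}\rho_n^{1/d}\Pi_n .
\]
System \eqref{gen} holds with $\Pi=\Pi_n$ and $S=\mu\nabla u_n+((\mu+\lambda)\dv u_n-\pi_n)I$. By Theorem~\ref{thgain}, $Z(\tau)$ is finite and
\[
Z(\tau)\le CY(\tau)+C\int_{Q_\tau}(\Pi_n+\rho_n^q).
\]
Splitting at a large value of $\rho_n$ and using $q<\gamma+1/d$, we get for every $\eps>0$
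\[
\int_{Q_\tau}(\Pi_n+\rho_n^q)\le\eps Z(\tau)+C_\eps .
\]
Hence $Z\le CY$. Next, \eqref{ptw}, \eqref{en} and the inequality $|u|\rho^{(q+1)/2}\le\rho|u|^2+\rho^q$ yield
\[
Y(\tau)\le C+C\int_{Q_\tau}\rho_n^q+C\int_0^\tau Y\le C+\frac12Y(\tau)+C\int_0^\tau Y.
\]
Gronwall's lemma bounds $Y$, and then $Z$ and $\pi_n$.

The mass is bounded below and $\rho_n$ is bounded in $L^\infty L^\gamma$. So $|\{\rho_n(t)\ge\eps_0\}|\ge\eps_0$ for some fixed $\eps_0>0$, and Poincar\'e's inequality bounds $u_n$ in $L^2H^1$. The last bound is Theorem~\ref{thmom}.
\end{proof}

\section{Technical preliminaries}

In this section $\cT$ is a flat torus of dimension $N$, and inequalities between symmetric matrices are in the sense of quadratic forms. We use three standard facts about $W^{2,\infty}(\cT)$. The Hessians of two functions agree a.e.\ on the set where the functions agree. For a constant matrix $B$, one has $\int_\cT\det(B+D^2\vp)=|\cT|\det B$. The map $\vp\mapsto\det(B+D^2\vp)$ is sequentially weak-$*$ continuous from $W^{2,\infty}$ to $L^\infty$.

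\subsection{Convex envelopes}

The following lemma is classical (compare \cite{KK}).

\begin{lemma}\label{envl}
Let $B,B'$ be positive definite, and let $w\in C(\cT)$ satisfy $B+D^2w\le B'$ in distributions. There is a function $\env_Bw\in W^{2,\infty}(\cT)$ with $\env_Bw\le w$ such that
\[
0\le B+D^2\env_Bw\le B',\qquad\det(B+D^2\env_Bw)=0\ \text{ a.e.\ on }\{\env_Bw<w\}.
\]
\end{lemma}

\begin{proof}
Let $\Psi(z)=w(z)+\frac12Bz\cdot z$ on $\R^N$, let $\Psi^{**}$ be its convex envelope, and set $\env_Bw=\Psi^{**}-\frac12Bz\cdot z$. A lattice translation changes $\Psi$ by an affine function, so $\env_Bw$ is periodic.

As $\Psi$ is superlinear, each $z$ is a finite convex combination $\sum\lambda_iz_i$ with $\lambda_i>0$ and $\Psi^{**}(z)=\sum\lambda_i\Psi(z_i)$. Then
\[
0\le\Psi^{**}(z+y)+\Psi^{**}(z-y)-2\Psi^{**}(z)\le\sum_i\lambda_i\big(\Psi(z_i+y)+\Psi(z_i-y)-2\Psi(z_i)\big)\le B'y\cdot y.
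\]
If $\Psi^{**}(z)<\Psi(z)$, the $z_i$ are not all equal, and $\Psi^{**}$ is affine on an open segment through $z$. Its Hessian at $z$, if it exists, is then singular.
\end{proof}

\subsection{The choice of the test functions}

\begin{proposition}\label{obst}
Let $B_0\le\dots\le B_J$ and $C_0,\dots,C_J$ be positive definite matrices with $0\le C_0-B_0\le\dots\le C_J-B_J$. Let $f\ge0$ be continuous with $\int_\cT f<|\cT|\det B_0$. Then there are $\vp_0\ge\dots\ge\vp_J$ in $W^{2,\infty}(\cT)$ such that, with
\[
M_j=B_j+D^2\vp_j,\qquad S_j=\{\vp_j>\vp_J\},
\]
the following hold:
\begin{itemize}
\item[(a)] $0\le M_j\le C_j$ a.e.;
\item[(b)] $\tr(C_j^{-1}M_j)\ge1$ a.e.\ on $S_j$;
\item[(c)] $(\det M_j)^{1/N}\ge f^{1/N}\big(1-\tr(C_j^{-1}M_j)\big)$ a.e.;
\item[(d)] $\int_{S_j}\det(B_{j+1}+D^2\vp_j)\le\int_\cT f$ for $j<J$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\eps>0$ and put $\vp_{-1}=0$. Call a family $(\vp_0,\dots,\vp_J)$ \emph{admissible} if it satisfies (a) and, for $0\le j\le J$,
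\begin{equation}\label{super}
\det M_j\le f+\eps^{-1}(\vp_j-\vp_J)_+\qquad\text{a.e.\ on }\{\vp_j<\vp_{j-1}\}.
\end{equation}
Call it \emph{ordered} if $0\ge\vp_0\ge\dots\ge\vp_J$. The zero family has both properties.

\smallskip
\emph{Step 1: Lowering one function.} Take an admissible family, an index $j$, and a continuous $w\le\vp_j$ with $B_j+D^2w\le C_j$. Replace $\vp_j$ by $\tilde\vp_j=\env_{B_j}w$. Property (a) is preserved.

Condition \eqref{super} is preserved for each index other than $j$, because the set on which it is imposed can only shrink and its right side can only grow. For the index $j$, it holds a.e.\ where $\tilde\vp_j<w$, since the determinant vanishes there. It also holds a.e.\ where $\tilde\vp_j=\vp_j$, since both sides are unchanged. So the new family is admissible as soon as \eqref{super} holds on
\begin{equation}\label{check}
\{\tilde\vp_j=w<\min(\vp_j,\vp_{j-1})\}.
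\end{equation}

The choice $w=\min(\vp_j,\vp_{j-1})$ is allowed because $C_j-B_j$ is nonnegative and increases with $j$. For it the set \eqref{check} is empty. Making this replacement for $j=0,\dots,J$ in turn, we see that every admissible family lies above an ordered admissible one.

\smallskip
\emph{Step 2: Ordered admissible families satisfy} (d). Let $S_{-1}=\{\vp_J<0\}$, so that $S_{-1}\supset S_0\supset\dots\supset S_J=\emptyset$. Put $a_{J+1}=0$ and
\[
a_j=\int_{S_{j-1}}\det(B_j+D^2\vp_{j-1}),\qquad0\le j\le J .
\]
Outside $S_{j-1}$ we have $\vp_{j-1}=\vp_j$. Also $\det(B_j+D^2\vp_{j-1})$ and $\det M_j$ have the same integral over $\cT$. Hence $a_j=\int_{S_{j-1}}\det M_j$.

On $S_{j-1}\setminus S_j$ we have $\vp_j=\vp_J<\vp_{j-1}$, so $\det M_j\le f$ by \eqref{super}. On $S_j$ we use $0\le M_j\le B_{j+1}+D^2\vp_j$. This gives
\[
a_j\le\int_{S_{j-1}\setminus S_j}f+a_{j+1},\qquad\text{hence}\qquad a_j\le\int_\cT f .
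\]
This proves (d). The case $j=0$ reads $|S_{-1}|\det B_0\le\int f$, so $S_{-1}\ne\cT$. Thus all the $\vp_j$ vanish at some point.

\smallskip
\emph{Step 3: A minimal family.} By (a) and Step 2, the ordered admissible families form a bounded subset of $(W^{2,\infty})^{J+1}$. This subset is closed under uniform convergence. Indeed, test \eqref{super} with a nonnegative function compactly supported in the limiting open set $\{\vp_j<\vp_{j-1}\}$, and use the weak continuity of the determinant. So some ordered admissible family minimizes $\sum_j\int\vp_j$. By Step 1 it minimizes this sum among all admissible families.

We claim that, for each $j$ and at a.e.\ point,
\begin{equation}\label{alt}
\tr(C_j^{-1}M_j)\ge1\qquad\text{or}\qquad\det M_j\ge f+\eps^{-1}(\vp_j-\vp_J).
\end{equation}
Otherwise both fail at some $z_0$ where $\vp_j$ has a second order Taylor polynomial $\Theta$. In particular $0\le M_j(z_0)<C_j$. Choose $\delta>0$ so that
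\[
M_j(z_0)+2\delta I\le C_j,\qquad\det(M_j(z_0)+2\delta I)<f(z_0)+\eps^{-1}(\vp_j-\vp_J)(z_0).
\]
Let $\Theta_r=\Theta+\delta(|z-z_0|^2-r^2/2)$. For small $r$ we have $\Theta_r>\vp_j$ near the sphere $|z-z_0|=r$. Define $w=\min(\vp_j,\Theta_r)$ inside this sphere and $w=\vp_j$ outside. Then $B_j+D^2w\le C_j$ and $w(z_0)<\vp_j(z_0)$.

On the set \eqref{check} we have $\tilde\vp_j=\Theta_r$, so the new determinant equals $\det(M_j(z_0)+2\delta I)$ a.e. By continuity of $f$, $\vp_j$ and $\vp_J$, condition \eqref{super} holds there when $r$ is small. Step 1 then gives an admissible family with a smaller sum, which is a contradiction.

\smallskip
\emph{Step 4: The limit $\eps\to0$.} The $W^{2,\infty}$ bound does not depend on $\eps$. So a sequence of minimal families converges uniformly and weak-$*$ in $W^{2,\infty}$. By \eqref{alt} each of them satisfies (c). Since $\det^{1/N}$ is concave, (a) and (c) define a closed convex set of matrix fields, and they pass to the limit.

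On a compact subset of the limiting set $S_j$, the term $\eps^{-1}(\vp_j-\vp_J)$ eventually exceeds $\det C_j$. The first alternative in \eqref{alt} then holds there, and (b) follows. The same compact sets and the weak continuity of the determinant give (d).
\end{proof}

\section{Proof of Theorem \ref{thgain}}

Let $N=d+1$ and $\cT=(\R/2\tau\Z)\times\T^d$. In this section $C$ depends only on $d,\gamma,c,\bar M$. For an $N\times N$ matrix $M$, we write $M_{00}$ for the time-time entry and $\tr_xM$ for the trace of the spatial block.

\subsection{The space-time tensor}

Extend $\rho,\Pi,S$ to $\cT$ as even functions of $t$, and $u$ as an odd function. Following \cite{Se}, set
\[
A=\begin{pmatrix}\rho&\rho u^{\mathsf T}\\ \rho u&\rho u\otimes u+\Pi I\end{pmatrix}\in L^1(\cT).
\]
Then $A\ge\diag(0,\Pi I)\ge0$ and $\det A=\rho\,\Pi^d$.

For smooth $\vp$ on $\cT$, let $\phi(t,x)=\vp(t,x)+\vp(-t,x)$. Its time derivative vanishes at $t=0$ and $t=\tau$. Test the two equations in \eqref{gen} with $\partial_t\phi$ and $\nabla_x\phi$ on $Q_\tau$ and add the results:
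\[
\int_\cT A:D^2\vp=\int_{Q_\tau}A:D^2\phi=\int_{Q_\tau}S:D_x^2\phi+\Big[\int_{\T^d}\rho u\cdot\nabla_x\phi\Big]_0^\tau .
\]
The time traces of $\rho u$ are measures of total variation at most $\sqrt{\bar MY}$. By mollification we obtain, for every $\vp\in W^{2,\infty}(\cT)$,
\begin{equation}\label{test}
\int_\cT A:D^2\vp\le C\sqrt Y\,\big(\|D_x^2\vp\|_{L^2}+\|\nabla_x\vp\|_{L^\infty}\big).
\end{equation}

\subsection{The size of the sets $S_j$}

Let $a=(1+\gamma)/2$, $\omega=4N$ and $\kappa=Y/\tau\ge1$. For $j\ge0$ put
\[
K_j=\kappa\,\omega^{j+1},\qquad h_j=\kappa\,\omega^{aj},\qquad b_j=2-\frac1{j+1}.
\]
Because $1<a<\gamma$,
\begin{equation}\label{sums}
\sum_{j\ge0}(j+2)^{2d}\Big(\frac{K_j}{h_j}+\frac{h_j^{1/\gamma}}{K_j}\Big)\le C .
\end{equation}
Fix $J\ge1$, a continuous $f\ge0$ with $\int_\cT f\le Y$, and a number $H\ge h_J$ to be chosen later. Set
\[
B_j=\diag(h_j,b_jI),\qquad C_j=K_j\diag(H,I),\qquad0\le j\le J .
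\]
We have $|\cT|\det B_0=2Y$, $B_0\le C_0$, and
\[
0<G_j:=B_{j+1}-B_j\le\diag(H,I)\le C_{j+1}-C_j .
\]
So Proposition~\ref{obst} applies. By (b), a.e.\ on $S_j$,
\[
\det(M_j+G_j)\ge\det G_j\,\tr(G_j^{-1}M_j)\ge\det G_j\,K_j\tr(C_j^{-1}M_j)\ge(j+2)^{-2d}h_jK_j .
\]
Property (d) now gives
\begin{equation}\label{size}
|S_j|\le\frac{(j+2)^{2d}\,Y}{h_jK_j},\qquad0\le j<J .
\end{equation}

Let $\ell(z)$ be the smallest $j\ge0$ such that $z\notin S_j$. Then $\vp_i(z)=\vp_J(z)$ for all $i\ge\ell(z)$, and so
\begin{equation}\label{level}
D^2\vp_i=D^2\vp_j\quad\text{a.e.\ on }\{\ell=j\},\qquad j\le i\le J .
\end{equation}

\subsection{The viscous term}

The matrix $I+D_x^2\vp_0$ lies between $0$ and $K_0I$ and has mean $I$. Hence
\[
\int_\cT|I+D_x^2\vp_0|^2\le dK_0|\cT|\le CY .
\]
On $\{\ell=j+1\}\subset S_j$, (a) and \eqref{level} give $|D_x^2\vp_i|\le CK_j$ for every $i$. Therefore, by \eqref{size} and \eqref{sums},
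\[
\|D_x^2\vp_i\|_{L^2}^2\le CY+C\sum_{j<J}K_j^2|S_j|\le CY .
\]
Also $|\nabla_x\vp_i|\le C$, since $\vp_i$ is periodic and $D_x^2\vp_i\ge-2I$. Thus \eqref{test} yields
\begin{equation}\label{visc}
\int_\cT A:D^2\vp_i\le CY,\qquad0\le i\le J .
\end{equation}

\subsection{The density term}

Define $\tilde M_i=M_{\min(i,\ell+1)}\ge0$ and
\[
X=\max_{0\le i\le J}\int_\cT A:\tilde M_i<\infty .
\]
By \eqref{level}, $\tilde M_i=D^2\vp_i+B_{\min(i,\ell+1)}$ a.e. We have $b_j\le2$ and $h_1\int_\cT\rho\le CY$. So \eqref{visc} and \eqref{genb} give
\begin{equation}\label{X1}
X\le CY+\sum_{j<J}h_{j+2}\int_{S_j}\rho .
\end{equation}

Let $Z_j=\{(M_j)_{00}>HK_j/2\}$. The function $(M_j)_{00}$ is nonnegative with mean $h_j$, so $|Z_j|\le2h_j|\cT|/H$. As $\rho$ is integrable, we can fix $H$ so large that
\[
\sum_{j<J}h_{j+2}\int_{Z_j}\rho\le1 .
\]
On $S_j\setminus Z_j$, property (b) gives $\tr_xM_j\ge K_j/2$. Since $\tilde M_j=M_j$ on $S_j$,
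\[
\frac{cK_j}2\int_{S_j\setminus Z_j}\rho^\gamma\le\int_{S_j}\Pi\,\tr_xM_j\le X .
\]
H\"older's inequality and \eqref{size} then imply
\[
h_{j+2}\int_{S_j\setminus Z_j}\rho\le Ch_j\Big(\frac X{K_j}\Big)^{1/\gamma}|S_j|^{1-1/\gamma}\le C(j+2)^{2d}\,\frac{h_j^{1/\gamma}}{K_j}\,X^{1/\gamma}Y^{1-1/\gamma}.
\]
Insert this in \eqref{X1} and use \eqref{sums}. We get $X\le CY+CX^{1/\gamma}Y^{1-1/\gamma}$, and therefore $X\le CY$.

\subsection{Conclusion}

Outside $S_{J-1}$ we have $\ell<J$ and $\tilde M_J=M_{\ell+1}=M_\ell+G_\ell\le2C_\ell$. Hence $\tr(C_{\ell+1}^{-1}M_{\ell+1})\le2N/\omega=1/2$, and (c) gives $\det\tilde M_J\ge2^{-N}f$ there. For nonnegative matrices $A:M\ge N(\det A\det M)^{1/N}$, so
\[
\int_{\cT\setminus S_{J-1}}(\rho\,\Pi^d)^{1/N}f^{1/N}\le CY .
\]
The integrand is integrable and independent of $J$, and $|S_{J-1}|\to0$ as $J\to\infty$ by \eqref{size}. So the bound holds with the integral over all of $\cT$.

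This is true for every continuous $f\ge0$ with $\int f\le Y$. By duality between $L^N$ and $L^{N/d}$,
\[
\|(\rho\,\Pi^d)^{1/N}\|_{L^{N/d}}\le CY^{d/N},
\]
which is the claim. \qed

\section{Proof of Theorem \ref{thcomp}}

We derive an equation for the Young measure of the density and show that its solution is a Dirac mass. Equations of this kind appear in \cite{Hi,PS}. Let $\cB$ be the set of $b\in C^1([0,\infty))$ that are constant for large $s$. Let $T_k\in\cB$ be concave and nondecreasing, with $T_k(s)=s$ for $s\le k$.

\subsection{Weak limits}\label{weak}

By Lemma~\ref{bounds} we may assume that $u_n\rightharpoonup u$ in $L^2H^1$, that $\rho_n\to\rho$ in $C([0,T];L^\gamma\text{ weak})$, and that $\rho_n$ generates a Young measure $\nu_{t,x}$ on $[0,\infty)$. We write $\av F=\int F(t,x,s)\,d\nu_{t,x}(s)$. Then
\begin{equation}\label{mom}
\rho=\av s,\qquad\int_Q\av{s^{\gamma+1/d}}<\infty .
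\end{equation}
For $b\in\cB$, Lemma~\ref{DL} gives
\begin{equation}\label{ren}
\partial_tb(\rho_n)+\dv(b(\rho_n)u_n)=(b-sb')(\rho_n)\dv u_n .
\end{equation}
Hence $b(\rho_n)\to\av b$ in $C([0,T];L^2\text{ weak})$, and so in $L^2H^{-1}$. It follows that $b(\rho_n)u_n\rightharpoonup\av bu$.

Let $m_n=\rho_nu_n$. By Lemma~\ref{bounds} and the Aubin--Lions--Simon lemma, we may assume $m_n\to m$ in $L^2H^{-1+\sigma}$. By the Cauchy--Schwarz inequality, $\|m_n-T_k(\rho_n)u_n\|_{L^1}\le Ck^{(1-\gamma)/2}$. Letting $n\to\infty$ and then $k\to\infty$ gives $m=\rho u$. By convexity of $|m|^2/\rho$, we have $\rho|u|^2\in L^\infty L^1$.

If $g\in L^1\cap H^{-1}$, $w\in H^1$ and $gw\in L^1$, then the duality pairing $(g,w)$ equals $\int gw$. This is seen by truncating $w$ and then mollifying. Consequently $m_n\otimes u_n\to m\otimes u$ against every test function that is smooth on $\overline Q$.

For the pressure, Lemma~\ref{bounds} gives
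\[
\int_{\{\rho_n>k\}}|p_n|\le Ck^{-1/d}+C|\{\rho_n>k\}|^{1/2},
\]
which tends to $0$ as $k\to\infty$, uniformly in $n$. Where $\rho_n\le k\le n$ we have $|p_n-P(\cdot,\rho_n)|\le r_n+\delta_nk^\Gamma$, and $\sup_{s\le k}|P|\in L^2(Q)$. Therefore $\av{|P|}\in L^1(Q)$ and
\begin{equation}\label{pb}
p_nb(\rho_n)\rightharpoonup\av{Pb}\quad\text{in }L^1(Q),\qquad b\in\cB .
\end{equation}
In particular $(\rho,u)$ solves \eqref{NS}, including the initial conditions, with $\av P$ in place of $P(\cdot,\rho)$.

\subsection{The effective flux}

Define
\[
\sD(t,x,s)=\dv u+\frac{P(t,x,s)-\av P}{\mu_*},\qquad\text{so that}\quad\av\sD=\dv u .
\]

\begin{lemma}\label{kin}
We have $\av{\sD^2}\in L^1(Q)$ and, for every $b\in\cB$,
\begin{equation}\label{kinetic}
\partial_t\av b+\dv(\av bu)=\av{(b-sb')\sD},\qquad\av b|_{t=0}=b(\rho_0).
\end{equation}
\end{lemma}

\begin{proof}
This is Lions's effective flux argument. Let $(m,u,p)$ stand for $(m_n,u_n,p_n)$ or for the limit, where $p=\av P$. Put $F=p-\mu_*\dv u$ and $\Omega=\nabla u-\nabla u^{\mathsf T}$. The momentum equation reads
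\[
\partial_tm+\dv(m\otimes u+FI-\mu\Omega)=0 .
\]
Let $\beta\in L^\infty(Q)$ solve $\partial_t\beta+\dv(\beta u)=g\in L^2(Q)$. With $\mathcal R=\nabla^2\Delta^{-1}$, set
\[
v=\nabla\Delta^{-1}\beta,\qquad\mathcal C(u,\beta)=(\mathcal R\beta)u-\mathcal R(\beta u).
\]
Then $\partial_tv+u\cdot\nabla v=\mathcal C(u,\beta)+\nabla\Delta^{-1}g$. The Coifman--Meyer commutator estimate (\cite{CM}, see also \cite[Chapter 5]{Li}) states that $\|\mathcal C(u,\beta)\|_{W^{1,r}}\le C\|u\|_{H^1}\|\beta\|_{L^{r_1}}$ for $2<r_1<\infty$ and $1/r=1/2+1/r_1$. Taking $r_1$ large and using Sobolev's embedding,
\begin{equation}\label{CM}
\|\mathcal C(u,\beta)\|_{H^{1-\sigma}}\le C\|u\|_{H^1}\|\beta\|_{L^\infty}.
\end{equation}
We claim that, for $\psi\in C_c^\infty(Q)$,
\begin{equation}\label{flux}
\begin{aligned}
\int_Q\psi F\beta={}&\int_Q\psi F\Big(\int_{\T^d}\beta\Big)-\int_Qv\cdot\big(m\,\partial_t\psi+(m\otimes u+FI-\mu\Omega)\nabla\psi\big)\\
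&-\int_0^T\big(\psi m,\ \mathcal C(u,\beta)+\nabla\Delta^{-1}g\big)\,dt .
\end{aligned}
\end{equation}
Mollify $\beta$ in $x$. By Lemma~\ref{DL}, $\beta_\eps$ solves the same equation with a source that converges to $g$ in $L^2$. For $\beta_\eps$ the field $\psi v$ is an admissible test function, which gives \eqref{flux}. Then let $\eps\to0$, using \eqref{CM} in the last term.

Now apply \eqref{flux} to $(m_n,u_n,p_n)$ and $\beta_n=b(\rho_n)$. The sources $g_n$ in \eqref{ren} converge weakly in $L^2$ to $\partial_t\av b+\dv(\av bu)$. The fields $v_n$ and the means of $\beta_n$ converge uniformly, so the first line converges. Both $\beta_n$ and $\mathcal R\beta_n$ converge strongly in $L^2H^{-1}$. Hence $\mathcal C(u_n,\beta_n)\to\mathcal C(u,\av b)$ in distributions, and weakly in $L^2H^{1-\sigma}$ by \eqref{CM}. Since $m_n\to m$ in $L^2H^{-1+\sigma}$, the second line converges too.

Comparing with \eqref{flux} for the limit and $\beta=\av b$, we find
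\[
(p_n-\mu_*\dv u_n)\,b(\rho_n)\to(\av P-\mu_*\dv u)\av b\quad\text{in distributions}.
\]
With \eqref{pb} this means $b(\rho_n)\dv u_n\rightharpoonup\av{b\sD}$ in $L^2$. By uniform approximation the same holds for every $b\in C([0,\infty])$. So \eqref{kinetic} follows from \eqref{ren}.

Finally, for a finite sum $\Xi=\sum\psi_i(t,x)b_i(s)$ with continuous factors,
\[
\Big|\int_Q\av{\Xi\,\sD}\Big|=\lim_n\Big|\int_Q\Xi(\cdot,\rho_n)\dv u_n\Big|\le C\Big(\int_Q\av{\Xi^2}\Big)^{1/2}.
\]
These sums are dense in $C(\overline Q\times[0,\infty])$, and $\av{|\sD|}\in L^1(Q)$. Hence $\av{\sD^2}\in L^1(Q)$.
\end{proof}

By \eqref{mom} and Lemma~\ref{bounds}, Theorem~\ref{thcomp} follows once we show that $\nu_{t,x}$ is a Dirac mass for a.e.\ $(t,x)$.

\subsection{Compactness argument in case (i)}

We follow individual particles. The use of a maximal function along trajectories comes from \cite{CDL}, and it takes the place of the weights of \cite{BJ,BJW}.

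\smallskip
\emph{Step 1: Trajectories.} Let $\mathsf m_t$ be the image of the measure $s\,d\nu_{t,x}(s)\,dx$ under $(x,s)\mapsto(x,y)=(x,\log s)$. Taking $b(s)=s\zeta(\log s)$ with $\zeta\in C_c^1(\R)$ in \eqref{kinetic} gives
\[
\partial_t\mathsf m+\dv_x(u\,\mathsf m)-\partial_y\big(\sD(t,x,e^y)\,\mathsf m\big)=0\quad\text{on }\T^d\times\R .
\]
The initial measure is the image of $\rho_0\,dx$ under $x\mapsto(x,\log\rho_0(x))$. Since $\gamma+1/d\ge2$, \eqref{mom} and Lemma~\ref{kin} give
\[
\int_Q\big(\rho|u|+\av{s|\sD|}\big)<\infty .
\]
This is the only place where $\gamma\ge2-1/d$ is used. Fix Borel representatives of all the fields. By Theorem~\ref{sup} there is a finite measure $\eta$ on absolutely continuous curves $(X,Y):[0,T]\to\T^d\times\R$ whose marginal at a.e.\ time $t$ is $\mathsf m_t$. For $\eta$-a.e.\ curve,
\[
\dot X=u(t,X),\qquad\dot Y=-\sD(t,X,e^Y),\qquad Y(0)=\log\rho_0(X(0)).
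\]

Each $Y$ is continuous, hence bounded. For a Borel function $g\ge0$ on $Q$,
\[
\int_{\{\max e^Y\le k\}}\int_0^Tg(t,X(t))\,dt\,d\eta\le\int_Qg\,\av{s\mathbf 1_{s\le k}}\le k\int_Qg .
\]
Letting $k$ range over the integers, we obtain
\begin{equation}\label{along}
g\in L^1(Q)\quad\Longrightarrow\quad\int_0^T|g(t,X(t))|\,dt<\infty\quad\text{for $\eta$-a.e.\ curve}.
\end{equation}
In particular, a.e.\ curve spends zero time in any given null subset of $Q$.

\smallskip
\emph{Step 2: At most one positive density at each point.} Outside a null set,
\[
|u(t,x)-u(t,x')|\le\dist(x,x')\big(g(t,x)+g(t,x')\big),
\]
where $g\in L^2(Q)$ is a multiple of the spatial maximal function of $|\nabla u|$ (see \cite{CDL}). Choose a $\sigma$-compact set of curves of full measure on which the properties of Step 1 hold for this null set, for $g$, and for all the $L_k$.

Suppose two such curves satisfy $X(t_0)=X'(t_0)$ for some $t_0$. Gronwall's lemma, applied forward and backward in time, gives $X=X'$. Hence $Y(0)=Y'(0)$. Choose $k$ with $|Y|,|Y'|\le\log k$. We have
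\[
\mu_*(\dot Y-\dot Y')=P(t,X,e^{Y'})-P(t,X,e^{Y}),
\]
so \eqref{H4} gives $\mu_*\frac d{dt}|Y-Y'|\le kL_k(t,X)\,|Y-Y'|$. Therefore $Y=Y'$.

Thus $\mathsf m_t$ is concentrated on a graph over $\T^d$ for a.e.\ $t$. Equivalently, for a.e.\ $(t,x)$ the restriction of $\nu_{t,x}$ to $(0,\infty)$ is carried by a single point.

\smallskip
\emph{Step 3: No mixing with vacuum.} Let $z=\nu_{t,x}(\{0\})$. In \eqref{kinetic} take $b(s)=\chi(s/\eps)$, with $\chi$ compactly supported and $\chi(0)=1$, and let $\eps\to0$. This gives
\[
\partial_tz+\dv(zu)=z\dv u+\alpha z,\qquad z|_{t=0}=\mathbf 1_{\{\rho_0=0\}},\qquad\alpha=\frac{P(\cdot,0)-\av P}{\mu_*}\in L^1(Q).
\]
By Lemma~\ref{DL}, the spatial mollifications $z_\eps\in W^{1,1}(0,T;C^1)$ satisfy $g_\eps:=\partial_tz_\eps+u\cdot\nabla z_\eps\to\alpha z$ in $L^1(Q)$. Along a.e.\ curve,
\[
z_\eps(t,X(t))=z_\eps(0,X(0))+\int_0^tg_\eps(t',X(t'))\,dt' .
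\]
Choose a sequence $\eps\to0$ such that $\sum_\eps(|g_\eps-\alpha z|+|z_\eps-z|)\in L^1(Q)$. Apply \eqref{along} to this sum and to $\alpha$. Also $z_\eps(0,X(0))\to0$ for a.e.\ curve, because $X(0)$ is distributed according to $\rho_0\,dx$. In the limit,
\[
z(t,X(t))=\int_0^t(\alpha z)(t',X(t'))\,dt'\quad\text{for a.e.\ }t .
\]
Gronwall's lemma gives $z(t,X(t))=0$ for a.e.\ $t$. Integrating in $\eta$ yields $\int_Q\rho z=0$.

So $\nu_{t,x}$ is a Dirac mass a.e.\ on $\{\rho>0\}$. On $\{\rho=0\}$ it equals $\delta_0$.

\subsection{Compactness argument in case (ii)}

Here $\rho$ need not belong to $L^2$. Instead, \eqref{H5} gives $c_0|s-s'|\le\mu_*|\sD(s)-\sD(s')|+\Lambda$. By Lemma~\ref{kin},
\[
\mathcal V:=\av{(s-\rho)^2}\le C\big(\av{\sD^2}+\Lambda^2\big)\in L^1(Q).
\]

\emph{Step 1: The limit is renormalized.} This step follows Feireisl \cite{Fe01}. Let $b\in\cB$ and $t_k=\av{T_k}$. By \eqref{kinetic} and Lemma~\ref{DL},
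\[
\partial_tb(t_k)+\dv(b(t_k)u)=(b-sb')(t_k)\dv u+b'(t_k)\av{(T_k-sT_k')\sD}.
\]
For large $k$ the last term vanishes unless $t_k\le k/2$. In that case $0\le T_k-sT_k'\le2|T_k-t_k|\mathbf 1_{s>k}$. Since $T_k$ is $1$-Lipschitz, the last term is bounded by $C\mathcal V^{1/2}\av{\sD^2\mathbf 1_{s>k}}^{1/2}$, which tends to $0$ in $L^1$. Hence $(\rho,u)$ satisfies \eqref{ren} with initial value $b(\rho_0)$.

\smallskip
\emph{Step 2: The entropy defect.} Let $\cH=\av{s\log s}-\rho\log\rho$. It vanishes where $\rho=0$. Elsewhere, Taylor's formula and Jensen's inequality for the probability measure $s\,d\nu/\rho$ give
\begin{equation}\label{Hb}
\frac12\Big\langle\frac{(s-\rho)^2}{\max(s,\rho)}\Big\rangle\le\cH\le\rho\log\Big(1+\frac{\mathcal V}{\rho^2}\Big)\le\mathcal V^{1/2}.
\end{equation}
In particular $\cH\in L^2(Q)$.

Choose $b_k\in\cB$ with $sb_k''=\chi_k$, where $\chi_k\in C_c((0,\infty))$ and $0\le\chi_k\uparrow1$. By \eqref{kinetic} and Step 1, $\cH_k=\av{b_k}-b_k(\rho)$ solves
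\[
\partial_t\cH_k+\dv(\cH_ku)=-\Big\langle\sD\int_\rho^s\chi_k\Big\rangle,\qquad\cH_k|_{t=0}=0 .
\]
By Taylor's formula, $0\le\cH_k\uparrow\cH$. The right side is dominated by $(\mathcal V\av{\sD^2})^{1/2}\in L^1$. Therefore
\[
\partial_t\cH+\dv(\cH u)=g:=-\frac1{\mu_*}\av{(s-\rho)(P(\cdot,s)-P(\cdot,\rho))}\in L^1(Q),\qquad\cH|_{t=0}=0 .
\]
By \eqref{H5} and \eqref{Hb},
\[
g\le\alpha\cH,\qquad\text{where}\quad\alpha=\frac{2\Lambda}{\mu_*}\mathbf 1_{\{c_0\rho\le\Lambda\}}\quad\text{and}\quad\alpha(1+\rho)\in L^1(Q).
\]

\emph{Step 3: The defect vanishes.} For $\delta>0$ let $\Phi(r,h)=rh/(h+\delta r)$. This function is homogeneous of degree one, and
\[
0\le\Phi_r\le1,\qquad r\Phi_r\le\frac h\delta,\qquad0\le\Phi_h\le\frac1\delta,\qquad h\Phi_h=r\,\frac{\delta rh}{(h+\delta r)^2}\le r .
\]
Apply Lemma~\ref{DL} to the pair $(\varrho_k,\cH)$, where $\varrho_k=T_k(\rho)+1/k$. By Step 1, the source in the equation for $\varrho_k$ is at most $(1/k+\varrho_k\mathbf 1_{\{\rho>k\}})|\dv u|$. Hence, for a.e.\ $t$,
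\[
\int_{\T^d}\Phi(\varrho_k,\cH)(t)\le\int_Q\Big(\frac1k+\frac\cH\delta\mathbf 1_{\{\rho>k\}}\Big)|\dv u|+\int_Q\alpha\,\cH\,\Phi_h(\varrho_k,\cH).
\]
The first integral on the right tends to $0$ as $k\to\infty$, because $\cH\in L^2$. So
\[
\int_{\{\rho(t)>0\}}\frac{\rho\cH}{\cH+\delta\rho}\le\int_{Q\cap\{\rho>0\}}\alpha\rho\,\frac{\delta\rho\cH}{(\cH+\delta\rho)^2}.
\]
As $\delta\to0$, dominated convergence gives $\int_{\{\cH(t)>0\}}\rho(t)=0$. Thus $\cH=0$ a.e., and $\nu_{t,x}=\delta_{\rho(t,x)}$ by \eqref{Hb}. \qed

\appendix

\section{Proof of Theorems \ref{thmom} and \ref{main}}

\subsection{Proof of Theorem \ref{thmom}}\label{appmom}

For $0<r\le1$, let $g_r$ be the spatial convolution of $g$ with the periodization of $c_dr^{-d}\exp(-\sqrt{1+|x/r|^2})$, normalized to have integral one. This kernel is at most $Cr^{-d}$, and $|\nabla g_r|\le r^{-1}|g|_r$. For $|V|\le1$ set
\[
\mathcal X_Vg(x)=\int_0^Tg(t,x+Vt)\,dt .
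\]

\emph{Step 1: Choice of a frame.} The $k$-th Fourier coefficient of $\mathcal X_Vg$ is $\int_0^Te^{2\pi itk\cdot V}\hat g(t,k)\,dt$. Plancherel's theorem in the variable $k\cdot V$ gives the usual smoothing estimate for the X-ray transform,
\[
\int_{|V|\le1}\|\mathcal X_Vg\|_{H^{1/2}}^2\,dV\le C\|g\|_{L^2(Q)}^2 .
\]
So we can fix $V$ such that the four functions $\mathcal X_{\pm V}S$ and $\mathcal X_{\pm V}|S|$ have $H^{1/2}$ norm at most $C$. Since $2\rho u=\rho(u-V)+\rho(u+V)$, it is enough by symmetry to estimate $w=\rho(u-V)$. With $\Sigma=\rho(u-V)\otimes(u-V)+\Pi I$, system \eqref{gen} gives
\begin{equation}\label{line}
\frac d{dt}\,w_r(t,x+Vt)=\dv(S_r-\Sigma_r)(t,x+Vt).
\end{equation}

\emph{Step 2: A determinant estimate.} Let $G=I+\mathcal X_V\Sigma_r$, $f=(\det G)^{1/(d-1)}$ and $\bar f=\int_{\T^d}f$. The function $f$ is smooth and positive. By \cite{YYL} there is a smooth periodic $\vp$ with $I+D^2\vp>0$ and $\det(I+D^2\vp)=f/\bar f$.

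Convexity gives $\|\nabla\vp\|_{L^\infty}+\|D^2\vp\|_{L^1}\le C$. Hence $\|\nabla\vp(\cdot+y)-\nabla\vp\|_{L^2}^2\le C|y|$, and $\|\nabla\vp\|_{H^{1/2-\eps}}\le C_\eps$ for small $\eps>0$. Integrate \eqref{line} in time and test with $\nabla\vp$. As in \cite{Se}, the inequality of arithmetic and geometric means gives
\[
d\,\bar f^{\,1-1/d}\le\int_{\T^d}G:(I+D^2\vp)\le C+\int_{\T^d}\mathcal X_VS_r:D^2\vp\le C+C_\eps\|\mathcal X_VS_r\|_{H^{1/2+\eps}}\le C_\eps r^{-\eps}.
\]
The largest eigenvalue of $G$ is at least $\tr G/d$. Every eigenvalue is at least $\mathcal X_V\Pi_r\ge c\,\mathcal X_V((\rho_r)^\gamma)$. With $\alpha=1/(d-1)$ we conclude that
\begin{equation}\label{proj}
\int_{\T^d}(\tr G)^\alpha\,\mathcal X_V((\rho_r)^\gamma)\le C_\eps r^{-2\eps}.
\end{equation}

\emph{Step 3: The momentum at scale $r$.} We have $|w|\le C(1+\tr\Sigma)$, so $\mathcal X_V|w_r|\le C\tr G$. A function of time is bounded by its mean plus its total variation. Hence \eqref{line} gives
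\[
\sup_t\,r|w_r(t,x+Vt)|\le C\tr G(x)+Cg(x),\qquad g=(\mathcal X_V|S|)_r .
\]
By Sobolev's embedding, $g$ is bounded in $L^{2d/(d-1)}$. We also use
\[
|w_r|^2\le\rho_r\,(\rho|u-V|^2)_r\le Cr^{-d}\rho_r .
\]
We estimate $\int_Qr^2|w_r|^2$ on three sets that cover $Q$.

On the lines $t\mapsto x+Vt$ with $g(x)>\tr G(x)$, the function $r|w_r|$ is bounded in $L^{2d/(d-1)}$ and has $L^1$ norm at most $Cr$. By interpolation, these lines contribute at most $C$ times a positive power of $r$.

The set $\{\rho_r\le r^{\eps-2}\}$ contributes at most $r^\eps\int_Q\rho|u-V|^2\le Cr^\eps$.

At the remaining points $r|w_r|\le C\tr G$ and $\rho_r>r^{\eps-2}$. Therefore
\[
r^2|w_r|^2\le C(\tr G)^\alpha\,(r^{2-d}\rho_r)^{1-\alpha/2}\le C(\tr G)^\alpha(\rho_r)^\gamma\,r^{\,2\gamma-d(1-\alpha/2)-\gamma\eps}.
\]
The condition $\gamma>\gamma_d$ gives $2\gamma>d(1-\alpha/2)$. By \eqref{proj}, these points also contribute a positive power of $r$ when $\eps$ is small.

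Thus $\int_Qr^2|w_r|^2\le Cr^{5\sigma}$ for some $\sigma=\sigma(d,\gamma)\in(0,1/2)$. Finally,
\[
\|w\|_{L^2H^{-1+2\sigma}}^2\le C\sum_{r=2^{-j},\ j\ge0}r^{2-4\sigma}\|w_r\|_{L^2(Q)}^2\le C .\qquad\qed
\]

\subsection{Proof of Theorem \ref{main}}

By Theorem~\ref{thcomp}, $\nu_{t,x}=\delta_{\rho(t,x)}$, and so $\av P=P(\cdot,\rho)$. By Section~\ref{weak}, $(\rho,u)$ solves \eqref{NS} and lies in the stated spaces. Equation \eqref{kinetic} becomes the renormalized continuity equation.

It remains to pass to the limit in \eqref{en}, after integrating it against a nonnegative bounded function of $t$. We may assume $\rho_n\to\rho$ a.e. We have $\sqrt{\rho_n}\,u_n\rightharpoonup\sqrt\rho\,u$ in $L^2(Q)$, and $W_n=W$ for $s\le n$. Weak lower semicontinuity and Fatou's lemma handle the left side.

Since $q<\gamma+1/d$, $\rho_n\to\rho$ in $L^q(Q)$. The functions $\theta\rho_n$ are uniformly integrable because $\rho_n$ is bounded in $L^\infty L^\gamma$. So \eqref{ptw} and Vitali's theorem give
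\[
\pi_n\to(P-P_0)(\cdot,\rho)\ \text{ and }\ \frac{\nabla_xW_n(\cdot,\rho_n)}{\sqrt{\rho_n}}\to\frac{\nabla_xW(\cdot,\rho)}{\sqrt\rho}\quad\text{in }L^2(Q),
\]
and $\partial_tW_n(\cdot,\rho_n)\to\partial_tW(\cdot,\rho)$ in $L^1(Q)$. The quotients are taken to be zero on vacuum. Hence the right side converges, and \eqref{energy} follows. \qed

\section{Transport equations and comparison of hypotheses}

\subsection{Renormalized solutions and superposition}

We call $(\rho,u)$ \emph{renormalized} if it satisfies \eqref{ren} for every $b\in\cB$, with initial value $b(\rho_0)$. The first part of the next lemma is the commutator lemma of R.~DiPerna and P.-L.~Lions \cite{DL}. The second part follows from it by the chain rule.

\begin{lemma}\label{DL}
Let $u\in L^2(0,T;H^1)$. Let $w\in L^2(Q;\R^k)$ solve $\partial_tw+\dv(wu)=g\in L^1(Q)$ componentwise, with initial value $w_0\in L^1$. For a spatial mollification $w_\eps$,
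\[
\dv(w_\eps u)-(\dv(wu))_\eps\to0\quad\text{in }L^1(Q),
\]
and in $L^2(Q)$ if $w$ is bounded. If $\Phi$ is $C^1$ with bounded gradient on a closed convex set containing the values of $w$, then
\[
\partial_t\Phi(w)+\dv(\Phi(w)u)=\nabla\Phi(w)\cdot g+\big(\Phi(w)-w\cdot\nabla\Phi(w)\big)\dv u,
\]
with initial value $\Phi(w_0)$. If $\Phi$ also depends on $(t,x)$ in a $C^1$ way, with $|\nabla_{t,x}\Phi|\le C(1+|w|)$, then $\partial_t\Phi+u\cdot\nabla_x\Phi$ is added to the right side.
\end{lemma}

The next result is L.~Ambrosio's superposition principle \cite[Theorem 3.4]{AC}. It applies to $\T^d\times\R$ through an embedding in a Euclidean space.

\begin{theorem}\label{sup}
Let $\mathsf m_t$ be nonnegative measures of bounded mass that solve $\partial_t\mathsf m+\dv(\mathsf v\,\mathsf m)=0$ with initial value $\mathsf m_0$. Assume that $\mathsf v$ is Borel and $\int_0^T\!\int|\mathsf v|\,d\mathsf m_t\,dt<\infty$. Then there is a finite measure on $C([0,T])$, concentrated on absolutely continuous integral curves of $\mathsf v$, whose marginal at time $t$ is $\mathsf m_t$ for $t=0$ and for a.e.\ $t$.
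\end{theorem}

\subsection{The hypotheses of Bresch, Jabin and Wang}\label{compare}

We justify Remark~\ref{limits}. The energy hypotheses (P1)--(P4) of \cite{BJW} provide a smooth $P_0$ with $|P-P_0|\le R+Cs^{\gamma/2}$ and
\[
P_0\ge C^{-1}s^\gamma-\Theta_1,\qquad|\partial_tP_0|\le Cs^q+\Theta_2,\qquad|\nabla_xP_0|\le Cs^{\gamma/2}+\Theta_3 .
\]
Here $R,\Theta_1\in L^2(Q)$, $\Theta_2\in L^1(Q)$ and $\Theta_3\in L^2L^{2d/(d+2)}$. We assume $\gamma\le q<\gamma+1/d$, which is no restriction when $\gamma\le(d+1)/2$.

Let $\bar P_0(t,s)$ be the spatial mean of $P_0$, and let $I_1$ be convolution with $\dist(x,0)^{1-d}$. Then $|P_0-\bar P_0|\le C_2(s^{\gamma/2}+I_1\Theta_3)$. The function
\[
R^*=\sup_s\big(|P_0-\bar P_0|-2C_2s^{\gamma/2}\big)_+
\]
involves only values of $s$ with $s^{\gamma/2}\le I_1\Theta_3$. So $R^*+|\nabla_xR^*|\le C(\Theta_3+I_1\Theta_3)$, and $R^*\in L^2(Q)$ by Sobolev's embedding. Thus $\bar P_0$ satisfies \eqref{H1} and \eqref{H3}.

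For large $s$, compare $\bar P_0(t,s)$ with its average over a time interval of length $\eps s^{\gamma-q}$ containing $t$. This gives
\[
\bar P_0\ge(C^{-1}-C\eps)s^\gamma-C_\eps s^{(q-\gamma)/2}-C .
\]
So \eqref{H2} holds after a cutoff in $s$.

Finally, (P5) bounds $|P(t,x,s)-P(t,y,s')|$. Use it for the pairs $(s,s')$ and $(s',s')$, average in $y$ against the normalized kernel of (P6), and let the width of the kernel tend to zero. For a.e.\ $(t,x)$ we obtain
\[
|P(t,x,s)-P(t,x,s')|\le\big(C(s^{\gamma-1}+s'^{\,\gamma-1})+2\tilde P(t,x)\big)|s-s'|
\]
with $\tilde P\in L^1(Q)$. This implies \eqref{H4}.

\begin{thebibliography}{99}

\bibitem{AC} L.~Ambrosio, G.~Crippa, Continuity equations and ODE flows with non-smooth velocity, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 144 (2014), 1191--1244.

\bibitem{BJ} D.~Bresch, P.-E.~Jabin, Global existence of weak solutions for compressible Navier--Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor, \emph{Ann. of Math.} 188 (2018), 577--684.

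\bibitem{BJW} D.~Bresch, P.-E.~Jabin, F.~Wang, Compressible Navier--Stokes equations with heterogeneous pressure laws, \emph{Nonlinearity} 34 (2021). Numbering follows arXiv:2007.03202.

\bibitem{BJW2} D.~Bresch, P.-E.~Jabin, F.~Wang, Global existence of weak solutions for compressible Navier--Stokes--Fourier equations with the truncated virial pressure law, arXiv:2305.07149.

\bibitem{CM} R.~Coifman, Y.~Meyer, On commutators of singular integrals and bilinear singular integrals, \emph{Trans. Amer. Math. Soc.} 212 (1975), 315--331.

\bibitem{CDL} G.~Crippa, C.~De~Lellis, Estimates and regularity results for the DiPerna--Lions flow, \emph{J. Reine Angew. Math.} 616 (2008), 15--46.

\bibitem{DL} R.~J.~DiPerna, P.-L.~Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989), 511--547.

\bibitem{Fe01} E.~Feireisl, On compactness of solutions to the compressible isentropic Navier--Stokes equations when the density is not square integrable, \emph{Comment. Math. Univ. Carolin.} 42 (2001), 83--98.

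\bibitem{Fe02} E.~Feireisl, Compressible Navier--Stokes equations with a non-monotone pressure law, \emph{J. Differential Equations} 184 (2002), 97--108.

\bibitem{FNP} E.~Feireisl, A.~Novotn\'y, H.~Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, \emph{J. Math. Fluid Mech.} 3 (2001), 358--392.

\bibitem{Hi} M.~Hillairet, Propagation of density-oscillations in solutions to the barotropic compressible Navier--Stokes system, \emph{J. Math. Fluid Mech.} 9 (2007), 343--376.

\bibitem{HPZ} G.~Hong, H.~Peng, C.~Zhu, Global renormalized finite-energy weak solutions to the three-dimensional compressible Navier--Stokes system on tori for $\gamma>4/3$, arXiv:2611.25843.

\bibitem{KK} B.~Kirchheim, J.~Kristensen, Differentiability of convex envelopes, \emph{C. R. Acad. Sci. Paris S\'er. I} 333 (2001), 725--728.

\bibitem{YYL} Y.~Y.~Li, Some existence results for fully nonlinear elliptic equations of Monge--Amp\`ere type, \emph{Comm. Pure Appl. Math.} 43 (1990), 233--271.

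\bibitem{Li} P.-L.~Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol.~2: Compressible Models}, Oxford University Press, 1998.

\bibitem{LZ} Y.~Liu, P.~Zhang, Compactness from fractional momentum bounds and weak solutions of the compressible Navier--Stokes equations, arXiv:2611.27830.

\bibitem{PS} P.~Plotnikov, J.~Soko\l owski, \emph{Compressible Navier--Stokes Equations: Theory and Shape Optimization}, Birkh\"auser, 2012.

\bibitem{Se} D.~Serre, Divergence-free positive symmetric tensors and fluid dynamics, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1209--1234.

\end{thebibliography}

\end{document}
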